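\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Two-to-one maps]
{Two-to-one maps, tree-like continua and Bing spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no continuum can be mapped exactly two-to-one onto a
tree-like continuum, and that no exactly two-to-one map is defined on
the pseudo-arc. This answers a question of Nadler and Ward from 1983
and a question of Mioduszewski from 1961. In both theorems only the
vanishing of the first cohomology of subcontinua is needed, together
with hereditary indecomposability in the second one. As an
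application, a planar or hereditarily decomposable continuum is a
two-to-one image of a continuum if and only if it is not tree-like.
\end{abstract}

\maketitle

\section{Introduction}

Spaces are separable and metrizable, and a map is a continuous
function. Continua are non-empty and may be degenerate. We call a map
$f\colon X\to Y$ {\em two-to-one} if every point of $Y$ has exactly
two preimages. \v{C}ech cohomology is denoted by $H^*$, and its
version with compact supports by $H^*_c$.

The study of two-to-one maps began with Harrold's theorem \cite{har}
that no such map is defined on an arc. We settle two old questions on
these maps, one about their ranges and one about their domains; see
\cite{h3} for a survey. To our knowledge both have remained open. For
$G=\Z$ or $G=\Z_2$, we say that a compactum is {\em hereditarily
$G$-acyclic} if $H^1(C;G)=0$ for each of its subcontinua $C$.
Tree-like continua, that is, inverse limits of finite trees, have this
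property for both groups.

Nadler and Ward \cite{nw} asked whether a tree-like continuum can be a
two-to-one image of a continuum. The answer is negative.

\begin{thm}\label{range}
Let $f\colon X\to Y$ be a two-to-one map of a compactum onto a
hereditarily $\Z$-acyclic continuum. Then $X$ is disconnected. In
particular, no tree-like continuum is a two-to-one image of a
continuum.
\end{thm}

This was known when $Y$ is a dendrite \cite{go}, when each
non-degenerate subcontinuum of $Y$ has an end point \cite{nw}, when
$Y$ is tree-like and hereditarily indecomposable \cite{h1}, and for
certain tree-like continua whose proper subcontinua are arcs
\cite{dhm}. Heath and Nall \cite{hn} excluded the case where $Y$ is
tree-like and both $X$ and $Y$ are hereditarily decomposable.

Our second theorem concerns domains. A compactum is a {\em Bing space}
if all of its subcontinua are indecomposable or, equivalently, if of
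any two intersecting subcontinua one contains the other. The
pseudo-arc is the unique non-degenerate chainable continuum which is a
Bing space. Mioduszewski \cite{mi} asked whether it admits a
two-to-one map. We show that it does not.

\begin{thm}\label{domain}
Let $X$ be a hereditarily $\Z_2$-acyclic Bing space and
$f\colon X\to Y$ a two-to-one map. Then for every component $C$ of $X$
there is exactly one other component $C^*$ with
$f(C)\cap f(C^*)\neq\varnothing$. In particular, no two-to-one map is
defined on a hereditarily indecomposable tree-like continuum, such as
the pseudo-arc.
\end{thm}

The last assertion was proved by Heath \cite{h2} for weakly confluent
maps. Theorems \ref{range} and \ref{domain} are proved in Sections 2
and 3, and some consequences are collected in Section 4.

Our approach has some resemblance to Valov's work \cite{va} on parametric Bing
and Krasinkiewicz maps. There a property of fibers is resolved into
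countably many conditions, one for each scale $1/m$. These are studied
by passing to limits of fibers and comparing intersecting continua,
and are put together by Baire's theorem. We work with the
fibers of one fixed map instead of a function space. The conditions
$\diam f^{-1}(y)\geq 1/m$ describe a finer, locally compact topology
on the set of fibers, and both proofs analyze its compact open sets.
The simplicial approximations of \cite{va} are not needed, and the
results of \cite{va} enter only in Corollary \ref{typical}.

Some other ingredients are classical. The involution which exchanges
the two points of each fiber, and its continuity on a dense open set,
are used in \cite{mi}. Reductions to minimal subcontinua and
confluence arguments appear in \cite{dhm} and \cite{h1}. The proof of
Proposition \ref{unique} follows the pattern of Sierpi\'nski's theorem
that a continuum has no non-trivial countable closed partition.

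We use the following standard facts without further comment. A class
in $H^1(A;G)$, with $A$ compact, is zero if it is zero on every
component of $A$. Hence in a hereditarily $G$-acyclic compactum every
closed set $A$ has $H^1(A;G)=0$, and the cohomological dimension with
respect to $G$ is at most one. For $G=\Z$ the universal coefficient
formula then gives $H^1(A;\Z_2)=0$ as well. For cohomology we refer to
\cite{br}, and for boundary bumping and composants to \cite{na}.

\section{Two-to-one maps onto acyclic continua}

We begin with a situation in which no two-to-one map is present. Let
$Y$ be a non-empty compactum, $\Gamma$ a locally compact space and
$\pi\colon\Gamma\to Y$ a bijective map. For $A\subset Y$ we write
$\Gamma_A=\pi^{-1}(A)$. A {\em piece} of $\Gamma_A$ is a non-empty
compact set which is open in $\Gamma_A$.

\begin{lem}\label{basic}
Let $A\subset Y$ be closed.
\begin{itemize}
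\item[(a)] The points of $A$ having a neighborhood $V$ in $A$ such
that $\Gamma_V$ lies in a compact subset of $\Gamma$ form a dense open
subset of $A$.
\item[(b)] Suppose $A$ is the intersection of a downward directed
family $\{A_\alpha\}$ of closed sets, and $W$ is a piece of
$\Gamma_A$. Then $W$ is contained in a piece of some
$\Gamma_{A_\alpha}$.
\end{itemize}
\end{lem}

\begin{proof}
The space $\Gamma_A$ is a union of compact sets $N_m$, $m\geq 1$. By
Baire's theorem, the interiors in $A$ of the sets $\pi(N_m)$ have
dense union. This gives (a).

For (b), take a compact neighborhood $N$ of $W$ in $\Gamma$ which is
disjoint from the closed set $\Gamma_A\setminus W$. The compact set
$\pi(\Fr N)$ misses $A$, so it misses some $A_\alpha$. Then
$N\cap\Gamma_{A_\alpha}$ is the required piece.
\end{proof}

\begin{pro}\label{piece}
If $Y$ is hereditarily $\Z$-acyclic, then $\Gamma$ has a piece.
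\end{pro}

\begin{proof}
Suppose it has none. By Lemma \ref{basic}(b) and Zorn's lemma, there
is a minimal non-empty closed set $A$ such that $\Gamma_A$ has no
piece. Replacing $Y$ by this set, we may assume:
\begin{itemize}
\item[$(*)$] $\Gamma$ has no piece, but $\Gamma_A$ has one for every
non-empty closed set $A\neq Y$.
\end{itemize}
In particular, $Y$ has more than one point. By Lemma \ref{basic}(a),
there is a non-empty open set $U\neq Y$ such that
$\Gamma_{\overline U}$ is compact. Put $A=Y\setminus U$ and
$D=A\cap\overline U$.

\smallskip
\textit{Claim $1$. If $W$ is a piece of $\Gamma_A$, then $\pi(W)$ is
clopen in $A$.}
\smallskip

Since $\Gamma_D$ is compact, $\pi$ maps it homeomorphically onto $D$.
So $D\cap\pi(W)$ is clopen in $D$. We have $H^1(Y;\Z)=0$, and the
Mayer--Vietoris sequence shows that
$$H^0(A;\Z)\oplus H^0(\overline U;\Z)\to H^0(D;\Z)$$
is onto. Thus there are maps $h_1\colon A\to\Z$ and
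$h_2\colon\overline U\to\Z$ with
$$h_1=h_2\ \text{ on } D\cap\pi(W),\qquad
h_1=h_2+1\ \text{ on } D\setminus\pi(W).$$
Define $h\colon\Gamma\to\Z$ by
$$h=\begin{cases}
h_2\circ\pi&\text{on }\Gamma_{\overline U},\\
h_1\circ\pi&\text{on }W,\\
h_1\circ\pi-1&\text{on }\Gamma_A\setminus W.
\end{cases}$$
These three sets are closed in $\Gamma$ and the formulas agree on
their intersections. So $h$ is continuous. It is also bounded; let $k$
be its maximum. The non-empty set
$$Y'=\pi\big(\{h\geq k\}\big)
=\{h_2\geq k\}\cup\big(\pi(W)\cap\{h_1\geq k\}\big)\cup\{h_1\geq k+1\}$$
is closed in $Y$. On the other hand, $\Gamma_{Y'}=\{h\geq k\}$ is open
in $\Gamma$, so it has no piece. By $(*)$, $Y'=Y$, which means that
$h$ is constant. Therefore $\pi(W)=h_1^{-1}(k)$, and the claim is
proved.

Now let $C$ be a component of $A$. By $(*)$, $\Gamma_C$ has a piece.
Apply Lemma \ref{basic}(b) to the family of clopen neighborhoods of
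$C$ in $A$. We get a piece $W$ of $\Gamma_A$ such that $\pi(W)$ meets
$C$. By Claim 1, $\pi(W)$ is a clopen neighborhood of $C$ in $A$.
Finitely many such neighborhoods cover $A$, so $\Gamma_A$ is compact.
Then $\Gamma=\Gamma_A\cup\Gamma_{\overline U}$ is compact and is a
piece of itself, contrary to $(*)$.
\end{proof}

Next, let $f\colon X\to Y$ be a two-to-one map between non-empty
compacta. Take for $\Gamma$ the set of fibers of $f$ with the
Hausdorff metric, and let $\pi(f^{-1}(y))=y$. This is a continuous
bijection. A limit of fibers of diameter $\geq 1/m$ is a subset of a
fiber and has at least two points, so it is a whole fiber. Hence the
fibers of diameter $\geq 1/m$ form a compact set, and $\Gamma$ is
locally compact.

\begin{lem}\label{split}
If $H^1(Y;\Z_2)=0$ and $\Gamma$ has a piece, then $X$ is disconnected.
\end{lem}

\begin{proof}
Let $W$ be a piece. We show first that every $y\in Y$ has an open
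neighborhood $N$ and a map $s_N\colon f^{-1}(N)\to\Z_2$ such that, for
$y'\in N$,
\begin{equation}\label{local}
s_N\text{ is non-constant on }f^{-1}(y')
\quad\Longleftrightarrow\quad y'\in\pi(W).
\end{equation}
If $y\notin\pi(W)$, take $N=Y\setminus\pi(W)$ and $s_N=0$. If
$y\in\pi(W)$, choose disjoint open neighborhoods $O_0,O_1$ of the two
points of $f^{-1}(y)$. The set $\mathcal O$ of fibers meeting both of
them is open in $\Gamma$, and we take $O_0,O_1$ so small that
$\mathcal O\subset W$. Choose $N$ disjoint from the compact set
$\pi(W\setminus\mathcal O)$ and such that
$f^{-1}(N)\subset O_0\cup O_1$. Put $s_N=i$ on $O_i\cap f^{-1}(N)$.
Then \eqref{local} holds.

By \eqref{local}, $s_N-s_{N'}$ is constant on every fiber over
$N\cap N'$. Since $f$ is closed, $s_N-s_{N'}=c_{NN'}\circ f$ for a map
$c_{NN'}\colon N\cap N'\to\Z_2$. These maps form a \v{C}ech cocycle.
As $H^1(Y;\Z_2)=0$, there are maps $c_N\colon N\to\Z_2$ with
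$c_{NN'}=c_N-c_{N'}$. So the maps $s_N-c_N\circ f$ combine to a map
$X\to\Z_2$. It is non-constant on each fiber belonging to $W$, and
therefore $X$ is disconnected.
\end{proof}

Proposition \ref{piece} and Lemma \ref{split} together prove Theorem
\ref{range}.

\section{Two-to-one maps on Bing spaces}

In this section $X$ is a non-empty hereditarily $\Z_2$-acyclic Bing
space and $f\colon X\to Y$ is two-to-one. All cohomology has
coefficients in $\Z_2$. Let $\varphi(x)$ be the point of
$f^{-1}(f(x))$ different from $x$. Then $\varphi$ is an involution
without fixed points, in general discontinuous. Put
$$\Gamma=\{(x,\varphi(x)):x\in X\},\qquad
\Delta=\{(x,x):x\in X\},\qquad R=\Gamma\cup\Delta.$$
Let $\pi\colon R\to X$ be the first projection and
$\tau\colon R\to R$ the exchange of coordinates. The set $R$ is
compact, and $\Gamma$ is open in $R$. So $\Gamma$ is locally compact
and $\pi|\Gamma$ is a continuous bijection onto $X$. We keep the
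notation $\Gamma_A=\Gamma\cap\pi^{-1}(A)$. Every piece of $\Gamma$ is
clopen in $R$.

We call a continuum $C\subset X$ {\em regular} if $\varphi|C$ is
continuous, that is, if $\Gamma_C$ is compact. The continua in
$\Gamma$ are precisely the sets $\Gamma_C$ with $C$ regular. If $C$ is
regular, so are $\varphi(C)$ and all subcontinua of $C$. The regular
continua containing a point $x$ form a chain under inclusion. Denote
their union by $T(x)$, and let
$$B(x)=\overline{T(x)},\qquad K(x)=\overline{\Gamma_{T(x)}}\subset R.$$
Both sets are continua, and $\pi(K(x))=B(x)$. Moreover,
$K(\varphi(x))=\tau K(x)$, and $T(y)=T(x)$ for all $y\in T(x)$.

If $B(x)$ is regular, we call it a {\em sink}; otherwise we call it a
{\em block}. Thus $B(x)$ is a block exactly when $K(x)$ meets
$\Delta$. The sinks are the maximal regular continua. They are
pairwise disjoint and $\varphi$ permutes them. An irregular continuum
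is not contained in a regular one, so the Bing property gives
\begin{equation}\label{sat}
B(x)\subset C\quad\text{whenever $C$ is an irregular continuum and
$x\in C$.}
\end{equation}

Acyclicity will be used through the transfer sequence. Suppose $U$ is
a locally compact subspace of $X$ with a free continuous involution
$\sigma$, and $p\colon U\to V$ is the orbit map. There is an exact
sequence
$$\cdots\to H^n_c(V)\xrightarrow{p^*}H^n_c(U)\xrightarrow{\tr}
H^n_c(V)\to H^{n+1}_c(V)\to\cdots,$$
and $p^*\circ\tr=\mathrm{id}+\sigma^*$. Since $V$ is locally
homeomorphic to $U$, its cohomological dimension over $\Z_2$ is at
most one. Hence $H^2_c(V)=0$, and
\begin{equation}\label{onto}
\tr\colon H^1_c(U)\to H^1_c(V)\quad\text{is onto.}
\end{equation}

\begin{lem}\label{sinks}
\begin{itemize}
\item[(a)] A point $x$ lies in a sink if and only if
$(x,\varphi(x))$ lies in a piece of $\Gamma$. For every sink $S$ and
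every open set $O\supset S$ there is a piece $W$ with
$\Gamma_S\subset W\subset\Gamma_O$.
\item[(b)] If $S$ is a sink, then $\varphi(S)\neq S$.
\end{itemize}
\end{lem}

\begin{proof}
(a) If $(x,\varphi(x))$ lies in a piece, then the continuum $K(x)$
lies in that piece, so $B(x)$ is a sink. Conversely, let $S$ be a sink
and $N\subset\Gamma_O$ a compact neighborhood of $\Gamma_S$ in
$\Gamma$. By the maximality of $S$, the set $\Gamma_S$ is a component
of $N$. So it is contained in a clopen subset $W$ of $N$ which misses
$\Fr N$. This $W$ is a piece.

(b) Otherwise $\varphi$ is a free continuous involution of $S$. Let
$V$ be its orbit space. Since $H^1(S)=0$, \eqref{onto} gives
$H^1(V)=0$. But $S\to V$ is a connected double covering, so
$H^1(V)\neq 0$.
\end{proof}

\begin{lem}\label{blocks}
Let $B=B(x)$ be a block, $K=K(x)$ and $E=\{z:(z,z)\in K\}$. Then:
\begin{itemize}
\item[(a)] $E$ is a non-empty, closed, nowhere dense subset of $B$;
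\item[(b)] $B(z)\subset E$ for every $z\in E$;
\item[(c)] $\tau K=K$, and in particular $\varphi(x)\in B$;
\item[(d)] no point of $B\setminus E$ lies in a sink;
\item[(e)] if $z\in E$ and $(z,\varphi(z))\in K$, then $z$ and
$\varphi(z)$ lie in the same component of $E$.
\end{itemize}
\end{lem}

\begin{proof}
Observe that for $y\in B\setminus E$ the only point of $K$ over $y$ is
$(y,\varphi(y))$.

(a) The set $E$ is closed, and it is non-empty because $B$ is a block.
By Lemma \ref{basic}(a), the distance from $y$ to $\varphi(y)$ is
locally bounded away from zero on a dense open subset of $B$. Since
$K\subset\overline{\Gamma_B}$, this subset misses $E$.

(b) Let $D$ be a regular continuum containing $z$. Then
$D\subsetneq B$ by \eqref{sat}. Let $L$ be the component of
$K\cap\pi^{-1}(D)$ containing $(z,z)$. As $L\neq K$, boundary bumping
gives a decreasing sequence of continua $L_n\subset K$ which contain
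$L$ properly and whose intersection is $L$. Each $\pi(L_n)$ meets $D$
and is not contained in $D$, so it contains $D$. Hence $\pi(L)=D$. But
$\pi^{-1}(D)$ is the disjoint union of the compact sets $\Gamma_D$ and
$\Delta\cap\pi^{-1}(D)$. So $L\subset\Delta$, and $D\subset E$. This
shows that $T(z)\subset E$, and $E$ is closed.

(c) Since $K(\varphi(x))=\tau K$, the continuum $B'=B(\varphi(x))$ is
a block with the same set $E$. Thus $B$ and $B'$ intersect, and by
symmetry we may assume that $B'\subset B$. If $T(\varphi(x))$
contained a point $y\in E$, then (b), applied to $B'$, would give
$B'=B(y)\subset E$. This contradicts (a) for $B'$. So
$T(\varphi(x))\subset B\setminus E$, and the observation above gives
$\Gamma_{T(\varphi(x))}\subset K$. Taking closures we get
$\tau K\subset K$, and hence $\tau K=K$.

(d), (e) The continuum $K$ meets $\Delta$, so it misses every piece of
$\Gamma$. By Lemma \ref{sinks}(a), $B(z)$ is a block whenever
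$(z,\varphi(z))\in K$. This proves (d). In the situation of (e), apply
(c) to the block $B(z)$ and use (b) to get
$z,\varphi(z)\in B(z)\subset E$.
\end{proof}

\begin{lem}\label{connected}
The set $E$ from Lemma \ref{blocks} is connected.
\end{lem}

\begin{proof}
Let $K_E=K\cap\pi^{-1}(E)$ and $U=K\setminus K_E$. The map $\pi$ takes
$U$ homeomorphically onto $B\setminus E$. By Lemma \ref{blocks}(c),(e),
both $K_E$ and $U$ are $\tau$-invariant. Since $U\subset\Gamma$,
$\tau$ acts freely on $U$. Let $p\colon U\to V$ be the orbit map. We
identify
$$H^1(B,E)=H^1(K,K_E)=H^1_c(U),\qquad H^1(K/\tau,K_E/\tau)=H^1_c(V).$$
Because $H^1(B)=0$, the coboundary
$\delta\colon H^0(E)\to H^1_c(U)$ is onto. Because $B$ is connected,
its kernel consists of the constant functions.

Let $u\colon E\to\Z_2$ be a map. By Lemma \ref{blocks}(e), the
function $u\circ\pi$ on $K_E$ is $\tau$-invariant, so it comes from a
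map $K_E/\tau\to\Z_2$. By the naturality of coboundaries,
$\delta u=p^*v$ for some $v\in H^1_c(V)$. As $\delta$ is onto, it
follows that $p^*$ is onto. Hence $\tau^*$ is the identity on
$H^1_c(U)$.

By \eqref{onto}, the class $v$ above is $\tr w$ for some
$w\in H^1_c(U)$. Therefore
$$\delta u=p^*\tr w=w+\tau^*w=0.$$
So every map $u\colon E\to\Z_2$ is constant.
\end{proof}

Call a continuum $C\subset X$ {\em saturated} if $B(x)\subset C$ for
all $x\in C$. Sinks and components of $X$ are saturated, and so are
irregular continua, by \eqref{sat}. In particular, every $B(x)$ is
saturated. The intersection of a chain of saturated continua is again
a saturated continuum.

\begin{lem}\label{exists}
Every saturated continuum contains a sink.
\end{lem}

\begin{proof}
By Zorn's lemma it contains a minimal saturated continuum $C$. Then
$C=B(x)$ for each $x\in C$. If $C$ were a block, Lemma
\ref{blocks}(a),(b) would give a point $z\in C$ with $B(z)\neq C$. So
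$C$ is a sink.
\end{proof}

The main step is that this sink is unique.

\begin{pro}\label{unique}
No continuum in $X$ contains two different sinks.
\end{pro}

\begin{proof}
Suppose that a continuum $C_0$ contains sinks $S_1\neq S_2$. By Lemma
\ref{sinks}(a), there are disjoint pieces $W_1\supset\Gamma_{S_1}$ and
$W_2\supset\Gamma_{S_2}$. The union of all pieces of $\Gamma$ is
covered by countably many of them. Taking differences, we write this
union as a disjoint union of compact open sets $W_1,W_2,W_3,\dots$,
some of which may be empty. The sets $F_n=\pi(W_n)$ are pairwise
disjoint compacta, and their union is the union of all sinks.

Call a continuum {\em mixed} if it meets at least two of the sets
$F_n$. For example, $C_0$ is mixed. If $C$ is regular, then $\Gamma_C$
is connected, so it is contained in any $W_n$ which it meets. Hence
mixed continua are irregular, and therefore saturated.

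\smallskip
\textit{Claim $2$. For each $n$, every mixed continuum contains a
mixed continuum disjoint from $F_n$.}
\smallskip

Suppose, to the contrary, that $C$ is mixed and all of its mixed
subcontinua meet $F_n$. Then $C$ meets $F_n$ and some $F_m$ with
$m\neq n$. Passing to a subcontinuum, we may assume that no proper
subcontinuum of $C$ meets both $F_n$ and $F_m$. Note that $C$ is still
mixed, so it is irregular and non-degenerate.

The continuum $C$ is not a block. Indeed, otherwise Lemma
\ref{blocks}(d) would show that the corresponding set $E$ contains
$C\cap F_n$ and $C\cap F_m$. But $E$ is a proper subcontinuum of $C$,
by Lemma \ref{blocks}(a) and Lemma \ref{connected}.

Consequently, for every $x\in C$ the set $B(x)$ is a proper
subcontinuum of $C$. By Lemma \ref{exists}, it meets some $F_j$. Let
$\{O_k\}$ be a countable base of non-empty open subsets of $C$. Denote
by $A_{jk}$ the union of those components of $C\setminus O_k$ which
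meet $F_j$. The sets $A_{jk}$ are closed, and we have just seen that
they cover $C$. By Baire's theorem, some $A_{jk}$ has non-empty
interior in $C$. Every composant of $C$ is dense, so it meets this
$A_{jk}$. Since $C$ is indecomposable, it follows that every point of
$C$ lies in a proper subcontinuum of $C$ which meets $F_j$. Here $j$
does not depend on the point.

Apply this to a point of $C\cap F_m$. The resulting proper
subcontinuum meets $F_m$, so it misses $F_n$ and is therefore not
mixed. Hence $j=m$. Now apply it to a point of $C\cap F_n$. We obtain
a proper subcontinuum meeting both $F_n$ and $F_m$. This contradiction
proves the claim.

By Claim 2, there are mixed continua
$C_0\supset C_1\supset C_2\supset\cdots$ with
$C_n\cap F_n=\varnothing$ for all $n\geq 1$. Their intersection is a
saturated continuum which misses every $F_n$. So it contains no sink,
contrary to Lemma \ref{exists}.
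\end{proof}

\begin{proof}[Proof of Theorem \ref{domain}]
By Lemma \ref{exists} and Proposition \ref{unique}, every component
$C$ of $X$ contains exactly one sink $S$. By Lemma \ref{sinks}(b),
$\varphi(S)$ is a different sink. So it lies in a component
$C^*\neq C$, and $f(C)\cap f(C^*)\supset f(S)$.

Suppose $C'\neq C$ is any component with
$f(C)\cap f(C')\neq\varnothing$. Then $\varphi(x)\in C'$ for some
$x\in C$. Since $B(x)\subset C$, Lemma \ref{blocks}(c) shows that
$B(x)$ is not a block. Hence $B(x)=S$, and $C'=C^*$.
\end{proof}

\section{Some consequences}

Nadler and Ward \cite{nw} proved that a continuum which contains a
non-unicoherent subcontinuum is a two-to-one image of some continuum.
Together with Theorem \ref{range}, this determines the two-to-one
images in two large classes.

\begin{thm}
Let $Y$ be a continuum which is planar or hereditarily decomposable.
Then $Y$ is a two-to-one image of a continuum if and only if $Y$ is
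not tree-like.
\end{thm}

\begin{proof}
One implication is Theorem \ref{range}. Suppose $Y$ is not tree-like.
A hereditarily decomposable and hereditarily unicoherent continuum is
tree-like \cite{co}. So, if $Y$ is hereditarily decomposable, the
theorem of Nadler and Ward applies.

If $Y\subset\mathbb C$, then $Y$ has non-empty interior or separates
the plane \cite{bi}. In the first case it contains a circle, and the
same theorem applies. In the second case we may assume that $0$ lies
in a bounded component of $\mathbb C\setminus Y$. The inclusion
$Y\to\mathbb C\setminus\{0\}$ then represents an element of a basis of
the free abelian group $H^1(Y;\Z)$. So it has no continuous square
root. Hence $\{z:z^2\in Y\}$ is a continuum, and squaring maps it
two-to-one onto $Y$.
\end{proof}

The restriction on $Y$ cannot be omitted, since Heath \cite{h4} found
a continuum which is neither tree-like nor a two-to-one image of a
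continuum.

Proposition \ref{piece} also says something about one-to-one maps.

\begin{cor}
Every bijective map from a connected locally compact space onto a
tree-like continuum is a homeomorphism.
\end{cor}

\begin{proof}
The domain has a piece. Being connected, it equals this piece and is
compact.
\end{proof}

Next, Theorem \ref{domain} yields a parity rule.

\begin{cor}
A disjoint union of $n\geq 1$ pseudo-arcs admits a two-to-one map if
and only if $n$ is even.
\end{cor}

\begin{proof}
If there is such a map, then $C\mapsto C^*$ is an involution without
fixed points on the set of components. If $n$ is even, identify the
components in pairs by homeomorphisms.
\end{proof}

Finally, Bing spaces occur as the fibers of typical maps, so Theorem
\ref{domain} has the following parametric form.

\begin{cor}\label{typical}
Let $p\colon X\to Y$ be a perfect surjection. In the source limitation
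topology, the space of maps $X\to[0,1]$ contains a dense
$G_\delta$-set of maps $g$ with the following property: no tree-like
continuum lying in a set $p^{-1}(y)\cap g^{-1}(t)$ admits a two-to-one
map.
\end{cor}

\begin{proof}
By \cite[Theorem 1.2]{va}, applied to the interval, there is a dense
$G_\delta$-set of maps $g$ for which all the sets
$p^{-1}(y)\cap g^{-1}(t)$ are Bing spaces. Theorem \ref{domain}
applies to their tree-like subcontinua.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bi} R.~H.~Bing, \textit{Snake-like continua}, Duke Math. J.
\textbf{18} (1951), 653--663.

\bibitem{br} G.~E.~Bredon, \textit{Sheaf Theory}, 2nd ed., Springer,
New York, 1997.

\bibitem{co} H.~Cook, \textit{Tree-likeness of dendroids and
$\lambda$-dendroids}, Fund. Math. \textbf{68} (1970), 19--22.

\bibitem{dhm} W.~D\c{e}bski, J.~Heath and J.~Mioduszewski,
\textit{Exactly two-to-one maps from continua onto some tree-like
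continua}, Fund. Math. \textbf{141} (1992), 269--276.

\bibitem{go} W.~H.~Gottschalk, \textit{On $k$-to-$1$ transformations},
Bull. Amer. Math. Soc. \textbf{53} (1947), 168--169.

\bibitem{har} O.~G.~Harrold, \textit{The non-existence of a certain
type of continuous transformation}, Duke Math. J. \textbf{5} (1939),
789--793.

\bibitem{h1} J.~Heath, \textit{$2$-to-$1$ maps with hereditarily
indecomposable images}, Proc. Amer. Math. Soc. \textbf{113} (1991),
839--846.

\bibitem{h2} J.~Heath, \textit{Weakly confluent, $2$-to-$1$ maps on
hereditarily indecomposable continua}, Proc. Amer. Math. Soc.
\textbf{117} (1993), 569--573.

\bibitem{h3} J.~Heath, \textit{Exactly $k$-to-$1$ maps: from
pathological functions with finitely many discontinuities to
well-behaved covering maps}, in: Continua, Lecture Notes in Pure and
Appl. Math. \textbf{170}, Dekker, New York, 1995, 89--102.

\bibitem{h4} J.~Heath, \textit{A non-treelike continuum that is not
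the $2$-to-$1$ image of any continuum}, Proc. Amer. Math. Soc.
\textbf{124} (1996), 3571--3578.

\bibitem{hn} J.~Heath and V.~C.~Nall, \textit{Tree-like continua and
$2$-to-$1$ maps}, Proc. Amer. Math. Soc. \textbf{132} (2004),
283--289.

\bibitem{mi} J.~Mioduszewski, \textit{On two-to-one continuous
functions}, Rozprawy Mat. \textbf{24} (1961).

\bibitem{na} S.~B.~Nadler, Jr., \textit{Continuum Theory: An
Introduction}, Dekker, New York, 1992.

\bibitem{nw} S.~B.~Nadler, Jr. and L.~E.~Ward, Jr., \textit{Concerning
exactly $(n,1)$ images of continua}, Proc. Amer. Math. Soc.
\textbf{87} (1983), 351--354.

\bibitem{va} V.~Valov, \textit{Parametric Bing and Krasinkiewicz maps:
revisited}, arXiv preprint, December 2008.

\end{thebibliography}

\end{document}
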